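\documentclass[a4paper,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}

\newcommand{\C}{\mathbb{C}}
\newcommand{\SL}{\mathrm{SL}_2}
\newcommand{\sli}{\mathfrak{sl}_2}
\newcommand{\Mon}{\mathrm{Mon}}
\newcommand{\Syst}{\mathrm{Syst}}
\newcommand{\Teich}{\mathrm{Teich}(S)}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\diff}{\mathrm{d}}
\newcommand{\wX}{\widetilde X}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cL}{\mathcal L}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}

\title[Isomonodromic deformations of systems]{Isomonodromic deformations of $\mathfrak{sl}_2$-systems over curves of arbitrary genus}
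\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We classify, up to finitely many exceptions on each curve, the irreducible holomorphic $\sli$-systems that can be deformed without changing their monodromy. On any compact Riemann surface of genus $g\geq2$, they are the pull-backs by ramified coverings, together with at most $N(g)$ other systems. At all remaining systems the Riemann--Hilbert mapping is locally finite and open, even where its differential degenerates. This gives a rigidity theorem for curves of any genus in compact quotients of $\SL(\C)$.
\newline
Nous classifions, \`a un nombre fini d'exceptions pr\`es sur chaque courbe, les $\sli$-syst\`emes holomorphes irr\'eductibles qui se d\'eforment \`a monodromie constante. Sur toute surface de Riemann compacte de genre $g\geq 2$, ce sont les images inverses par des rev\^etements ramifi\'es, et au plus $N(g)$ autres syst\`emes. Partout ailleurs, l'application de Riemann--Hilbert est localement finie et ouverte. On en d\'eduit un th\'eor\`eme de rigidit\'e pour les courbes des quotients compacts de $\SL(\C)$.
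\end{abstract}

\maketitle

\section{Introduction}

Fix a closed oriented surface $S$ of genus $g\geq2$, with fundamental group $\pi$, and put $G=\SL(\C)$. A {\bf system} is a pair $(X,A)$, where $X\in\Teich$ and
$$A=\begin{pmatrix}\alpha&\beta\\ \gamma&-\alpha\end{pmatrix}$$
is a matrix of holomorphic one-forms on $X$. A fundamental matrix is a solution $B:\wX\to G$ of $\diff B+AB=0$ on the universal cover. It determines a monodromy representation $\rho:\pi\to G$ through
$$B(kx)=B(x)\rho(k)^{-1},\qquad k\in\pi .$$
The system is irreducible if $A$ preserves no line of $\C^2$. Passing to conjugacy classes gives the Riemann--Hilbert mapping
$$\Mon:\Syst^{\rm irr}\longrightarrow\Xi^{\rm irr}$$
from irreducible systems to irreducible characters of $\pi$. Both spaces are complex manifolds of dimension $6g-6$.

We call an irreducible system {\bf rigid} if it is isolated in its fibre. Near such a system, $\Mon$ is a finite branched covering onto an open set. There is one evident source of non-rigid systems. Call $(X,A)$ a {\bf ramified pull-back} if $A=p^*A_Y$, where $(Y,A_Y)$ is a system and $p:X\to Y$ is a non-constant holomorphic map with at least one ramification point. Moving the branch values of $p$ changes $X$ and preserves the monodromy. By the theorem of de Franchis, the irreducible ramified pull-backs on a given curve come from finitely many maps $p$, and on a general curve there are none. We show that these examples account for all but finitely many non-rigid systems.

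\begin{theorem}\label{t:main}
For every $g\geq2$ there is an integer $N(g)$ with the following property. On every compact Riemann surface of genus $g$, the irreducible systems that are not rigid are the ramified pull-backs and at most $N(g)$ further conjugacy classes.
\end{theorem}

In genus two, Calsamiglia, Deroin, Heu and Loray proved that $\Mon$ is a local biholomorphism \cite{CDHL}, so that $N(2)=0$. They also pointed out the ramified pull-backs, and gave other families of systems, in every genus $g\geq3$, at which the differential of $\Mon$ has a kernel. Biswas and Dumitrescu \cite{BD}, and Markovi\'c and To\v si\'c (see \cite[\S1 and \S3]{LM}), then showed that $\Mon$ is a local biholomorphism at the generic point in every genus.

Those results concern first order deformations, whereas Theorem \ref{t:main} is about the locus where the first order gives no information. The kernel of the differential is the annihilator in $H^1(X,TX)$ of the products of entries of $A$ with holomorphic one-forms. On a hyperelliptic curve of genus at least three, for instance, it is non-zero at \emph{every} system. The theorem implies that, apart from pull-backs and finitely many exceptions, none of these infinitesimal deformations can be integrated. No hypothesis is made on the curve, on the zeros of $\det A$, or on the discreteness or faithfulness of the monodromy. We expect that $N(g)=0$ for all $g$, but we do not prove it.

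\vskip 0.3cm
{\bf Motivation.}
Let $\Gamma\subset G$ be a cocompact lattice. The threefold $G/\Gamma$ contains no complex surface \cite{HM}. As Ghys observed, holomorphic maps $X\to G/\Gamma$ are the same as fundamental matrices with monodromy in $\Gamma$; see \cite{CDHL}. Curves of genus at least two were found in one such threefold in \cite{BDHH}, and then in all of them by Lin and Markovi\'c \cite{LM}. The next question is whether these curves can move other than by the action of $G$. In genus two they cannot, by \cite{CDHL}. In general we obtain

\begin{corollary}\label{c:curves}
On each compact Riemann surface $X$ of genus $g\geq2$ there is a set of at most $N(g)$ conjugacy classes of systems with the following property. Let $\Gamma\subset G$ be any cocompact lattice, and let $f:X\to G/\Gamma$ be a generically injective holomorphic map whose system is not in this set. Then every small deformation of the pair $(X,f)$ is a translate of $f$.
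\end{corollary}

\vskip 0.3cm
{\bf Idea of the proof.}
Non-rigid systems form an algebraic set. If a curve carries infinitely many of them, some algebraic family of non-rigid systems therefore goes to infinity. Its rescaled fundamental matrices converge to an equivariant map from $\wX$ to a real tree, governed by a quadratic differential $q$ (Section \ref{s:trees}). This form of the WKB method is due to Katzarkov, Noll, Pandit and Simpson \cite{KNPS}; see also Dumas \cite{Dumas} for projective structures, and \cite{LM}.

We need to take the same limit along the isomonodromic deformations of these systems, over which we have no control at first. In Section \ref{s:poles} a Chern class computation shows that the deformations never run into a pole. In Section \ref{s:scalar} we bound the size of a system by its monodromy, up to a negative power of a holomorphic function of the curve. By Jensen's inequality this factor is harmless on average along analytic discs.

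In Section \ref{s:fold} we deduce that the limit map must \emph{fold} a neighbourhood of some zero of $q$ onto a segment. Otherwise the tree would determine the real parts of all periods of $q$, and no holomorphic deformation could exist. In Section \ref{s:corr} we let the parameter of the family turn around infinity. The maximum principle then propagates the fold to a compact curve in $X\times X$, which exhibits the systems as pull-backs. Section \ref{s:proof} assembles the proof.

\section{Non-rigid systems and pull-backs}\label{s:prelim}

Let $E_\rho$ be the holomorphic bundle on $X$ defined by $\rho:\pi\to G$. There is a system on $X$ with monodromy $\rho$ exactly when $E_\rho$ is trivial, and it is then unique up to conjugation. A rank two bundle with trivial determinant is trivial if and only if it is semistable and has two independent sections. In a holomorphic family, the set of parameters where the bundle is trivial is thus Zariski open in a closed analytic set. Over this set, frames can locally be chosen holomorphically. In particular the fibre of $\Mon$ over $\rho$ is homeomorphic to
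$$L_\rho=\{X\in\Teich:\ E_\rho\text{ is trivial on }X\}.$$

\begin{lemma}\label{l:dense}
The monodromy of an irreducible system is Zariski dense in $G$.
\end{lemma}

\begin{proof}
Otherwise it is virtually solvable. On a finite unramified cover, the connection then preserves a line subbundle. This subbundle has degree zero and lies in a trivial bundle, so it is constant, and $A$ is reducible.
\end{proof}

Let $\cM$ be the moduli space of genus $g$ curves with a level three structure. Irreducible systems, not taken up to conjugation, form an algebraic variety over $\cM$. Let $\cN$ be the set of those which are not rigid. The next statement is proved in the Appendix.

\begin{proposition}\label{p:algebraic}
The set $\cN$ is Zariski closed in the variety of irreducible systems.
\end{proposition}

We shall recognize pull-backs by means of curves in a covering of $X\times X$. For a normal subgroup $K\subset\pi$, put
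$$W_K(X)=(\wX\times\wX)\big/\{(k_1,k_2)\in\pi\times\pi:\ k_1^{-1}k_2\in K\}.$$
The image of the diagonal is a compact curve $\Delta\simeq X$ with $\Delta^2=2-2g<0$. A {\bf $K$-correspondence} on $X$ is an irreducible compact curve $C\subset W_K(X)$ which meets $\Delta$ and is different from it. Its degree is the larger of the degrees of its two projections to $X$.

\begin{lemma}\label{l:pullback}
If $X$ has a $K$-correspondence, then every irreducible system on $X$ with $\rho(K)\subset\{\pm1\}$ is a ramified pull-back.
\end{lemma}

\begin{proof}
The transport matrix
$$M(x,y)=B(x)B(y)^{-1}$$
induces a holomorphic map from $W_K(X)$ to the affine variety $\mathrm{PSL}_2(\C)$. It is constant on $C$, hence equal to $1$ there. Let $p_1,p_2$ be the projections of the normalization of $C$ to $X$. Differentiating gives $p_1^*A=p_2^*A$; in particular neither projection is constant.

Consider the field of meromorphic functions $f$ on $X$ with $p_1^*f=p_2^*f$. It contains the ratios of the entries of $A$, and these are not all constant, by irreducibility. So it is the function field of a curve $Y$, and we get $p:X\to Y$ with $p\circ p_1=p\circ p_2$. If $f$ is a non-constant element of this field, the entries of $A/\diff f$ also belong to it. Hence $A=p^*A_Y$, and $A_Y$ is holomorphic because $A$ is. Finally, the image of $C$ in $X\times X$ has a non-diagonal branch through a point $(x_0,x_0)$. Thus $p$ is not injective near $x_0$.
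\end{proof}

\begin{lemma}\label{l:closed}
For given $K$ and $d$, the set of $X\in\Teich$ having a $K$-correspondence of degree at most $d$ is closed.
\end{lemma}

\begin{proof}
Let $X_n\to X$, with correspondences $C_n$. These are connected compact curves of bounded area which meet $\Delta$, so they stay in a compact part of the family of surfaces $W_K$. By Bishop's theorem, a subsequence converges to an effective cycle $C_\infty$ in $W_K(X)$, homologous to $C_n$ for large $n$. Then $C_\infty\cdot\Delta>0$. Since $\Delta^2<0$, some component of $C_\infty$ other than $\Delta$ meets $\Delta$.
\end{proof}

From now on, $U\subset\Teich$ is a small ball with coordinate $t$. We assume that its closure embeds in an affine open set $\cM_0\subset\cM$ on which the bundles of holomorphic one-forms and of cubic differentials are algebraically trivial. Norms of differentials are taken in these trivializations, and the norm $\|A\|$ is chosen invariant under $\mathrm{SU}(2)$. We write $|A|$ for the least norm of a conjugate of $A$. To compare objects on nearby curves, we use local holomorphic coordinates $(t,z)$ on the universal curve.

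\section{Absence of poles}\label{s:poles}

A limit of trivial flat bundles need not be trivial. It is trivial, however, if either the monodromy or the curve is kept fixed.

\begin{proposition}\label{p:poles}
Let $X_s$ and $\rho_s:\pi\to G$ be holomorphic families of curves and of representations over a disc, one of which is constant. If $E_{\rho_s}$ is trivial on $X_s$ for all $s\neq0$, then $E_{\rho_0}$ is trivial on $X_0$.
\end{proposition}

For a constant curve, this is the analogue for the trivial bundle of Simpson's closedness conjecture. That conjecture was proved at stable points by Dimakis and Schulz in rank two \cite{DS}, and by Hu in any rank \cite{Hu}, using the determinant of cohomology. The following argument treats our two cases together.

\begin{proof}
The bundles form a holomorphic bundle $E$ on the total space of the family of curves. Its direct image is free of rank two near $s=0$; let $\psi_1,\psi_2$ be a basis. The determinant $\psi_1\wedge\psi_2$ is a function of $s$, non-zero for small $s\neq0$. Suppose that it vanishes at $0$. Then some non-trivial constant combination $\psi$ of $\psi_1,\psi_2$ vanishes at a point of $X_0$. It does not vanish identically on $X_0$, since it is not divisible by $s$. Its zeros are therefore isolated, and their number $c$, counted with multiplicities, is positive.

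Over $s\neq0$, complete $\psi$ to a unimodular holomorphic frame. Let $D$ be a smooth $G$-connection on $E$, with curvature $F$, and with matrix $\omega$ in this frame. The Chern--Weil formula for the relative second Chern class reads
\begin{equation}\label{e:CW}
\pm8\pi^2c=\int_{|s|\leq\varepsilon}\tr(F\wedge F)-\int_{|s|=\varepsilon}\tr\Big(\omega\wedge\diff\omega+\frac23\,\omega\wedge\omega\wedge\omega\Big).
\end{equation}

If $\rho_s$ is constant, take for $D$ the flat connection. Then $F=0$. The second integrand is a holomorphic three-form on a surface, so it vanishes as well.

If $X_s=X$ is constant, use a partition of unity to extend the connections along $X$ to a connection $D$ with $D^{0,1}=\bar\partial$. In a holomorphic frame its matrix is $A+\Theta\,\diff s$, where $A$ is a holomorphic family of one-forms on $X$ and $\Theta$ is smooth. Every term of $F$ contains $\diff s$, so $F\wedge F=0$. The second integrand reduces to $\tr(A\wedge\bar\partial\Theta)\wedge\diff s$, and its integral along $X$ is zero by Stokes' theorem.

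In both cases \eqref{e:CW} gives $c=0$, a contradiction.
\end{proof}

\begin{corollary}\label{c:Lclosed}
The set $L_\rho$ is a closed analytic subset of $\Teich$.
\end{corollary}

\begin{proof}
It is Zariski open in a closed analytic set. Hence every point of its closure is the centre of a holomorphic disc whose other points lie in $L_\rho$.
\end{proof}

\section{The scalar equation}\label{s:scalar}

For an irreducible system we have $\beta\neq0$. Eliminating the second unknown, we find that the first components of the solutions are the solutions of
\begin{equation}\label{e:scalar}
\beta y''-\beta'y'=Py,\qquad P=\beta(\alpha^2+\beta\gamma)+\alpha\beta'-\alpha'\beta .
\end{equation}
Here primes denote derivatives in a local coordinate, and $P$ is a holomorphic cubic differential on $X$. We first bound $P/\beta$ by the monodromy, and then $|A|$ by $P/\beta$. Let $\|\rho\|$ be the largest norm of $\rho(k)$, for $k$ in a fixed finite generating set of $\pi$.

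\begin{lemma}\label{l:logder}
There is a constant $C$ such that every irreducible system over $U$ satisfies
$$\|P\|\leq C\,\|\beta\|\,(1+\log\|\rho\|)^2 .$$
\end{lemma}

\begin{proof}
Put $R=1+\log\|\rho\|$. Identify $\wX$ with the unit disc, and choose concentric relatively compact discs $D\Subset D'$, independent of $X\in U$, such that $D$ contains a fundamental domain. Let $y$ be the entry of the first row of $B$ with the larger supremum on $D$. By equivariance, $\sup_{D'}|y|\leq e^{CR}\sup_D|y|$. The Poisson--Jensen formula then gives
$$\frac{y'}{y}=\sum_{j=1}^{n}\frac1{x-x_j}+\varphi\quad\text{on }D,\qquad\text{with } n,\ |\varphi|,\ |\varphi'|\leq CR .$$
The function $\sigma=R+\sum_j|x-x_j|^{-1}$ has integral $O(R)$ on $D$, and we have $|y'/y|\leq C\sigma$ and $|y''/y|\leq C\sigma^2$. By \eqref{e:scalar},
$$\int_D|P|^{1/2}\leq C\,\|\beta\|^{1/2}R .$$
The lemma follows, because $P$ lies in a finite dimensional space.
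\end{proof}

\begin{proposition}\label{p:bound}
For every irreducible closed subvariety $V\subset\cM_0$, there are a non-zero regular function $\Phi$ on $V$ and constants $C,N$ such that
$$|A|\leq C\,\Big(1+\frac{\|P\|}{\|\beta\|}\Big)^N\,|\Phi(X)|^{-N}$$
for all irreducible systems with $X\in V\cap U$.
\end{proposition}

\begin{proof}
If $f_j$ are homogeneous generators of the invariant polynomials of $A$, then $|A|\leq C\max_j|f_j(A)|^{1/\deg f_j}$. So it suffices to bound one invariant polynomial $f$. Let $I$ be the image of the variety of irreducible systems over $V$ under
$$(X,A)\longmapsto(X,\beta,P,f(A))\in V\times(\C^g\setminus\{0\})\times\C^{5g-5}\times\mathbb P^1,$$
and let $\bar I$ be its closure. Since $I$ is constructible, there is a non-zero regular function $\Phi$ on $V$ such that the fibre $I_X$ is dense in $\bar I_X$ whenever $\Phi(X)\neq0$.

We claim that for such $X$ the fibre $\bar I_X$ does not meet $\{f=\infty\}$. Otherwise there is a meromorphic germ $s\mapsto A_s$ of irreducible systems on $X$ such that $f(A_s)\to\infty$, while $(\beta_s,P_s)$ is holomorphic at $s=0$ and $\beta_0\neq0$. Represent generators of $\pi$ by loops avoiding the zeros of $\beta_0$. Computing the monodromy from \eqref{e:scalar}, we see that it extends holomorphically to $s=0$. By Proposition \ref{p:poles}, the $A_s$ are conjugate to a convergent family of systems. This contradicts $f(A_s)\to\infty$.

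Over $\{\Phi\neq0\}$, the projection of $\bar I$ which forgets $f$ is therefore finite. Hence $f$ satisfies a monic equation with regular coefficients over each affine open set $\{\Phi\beta^i\neq0\}$, where the $\beta^i$ are the coordinates of $\beta$. Conjugation by a diagonal matrix multiplies $\beta$ and $P$ by the same constant, so we may assume that the largest coordinate of $\beta$ equals $1$. The monic equation then gives the bound.
\end{proof}

\section{Limits of systems and maps to trees}\label{s:trees}

Let $\mathbb H=G/\mathrm{SU}(2)$, with origin $o$. We scale its hyperbolic distance so that
$$d(g_1^{-1}o,\,g_2^{-1}o)=\log\|g_1g_2^{-1}\|$$
for the operator norm. This is a plurisubharmonic function of $(g_1,g_2)$. A fundamental matrix $B$ defines a $\rho$-equivariant map $x\mapsto B(x)^{-1}o$ from $\wX$ to $\mathbb H$.

In this section and the next, limits of sequences are taken along a fixed non-principal ultrafilter. Let $R_n\to\infty$. We say that a sequence of irreducible systems $(X_n,A_n)$ is {\bf tame} at scale $R_n$ if $X_n\to X\in U$ and
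$$\|A_n\|\leq e^{o(R_n)},\qquad\|\beta_n\|\geq e^{-o(R_n)},\qquad\|P_n\|=O(R_n^2\|\beta_n\|).$$
Then $(\beta_n,P_n/R_n^2)/\|\beta_n\|$ has a limit $(\beta_\infty,P_\infty)$, and $q=P_\infty/\beta_\infty$ is a meromorphic quadratic differential on $X$. Put $h_n(x)=B_n(x)^{-1}o$. Let $T$ be the limit of the spaces $(\mathbb H,d/R_n)$, pointed at $h_n(x_*)$ for a base point $x_*$. It is a real tree.

\begin{proposition}\label{p:wkb}
For a tame sequence, the differential $q$ is holomorphic. The maps $h_n:\wX_n\to(\mathbb H,d/R_n)$ are asymptotically equicontinuous, and they converge to a $\pi$-equivariant map $h:\wX\to T$. If $q=0$, then $h$ is constant. Otherwise
\begin{equation}\label{e:wkb}
d(h(x),h(y))=\Big|\re\int_x^y\sqrt q\,\Big|
\end{equation}
whenever $x$ and $y$ are joined by a straight segment of the flat metric $|q|$ with no zero in its interior.
\end{proposition}

Before the proof, let us draw the local picture given by \eqref{e:wkb}. Let $x_0$ be a point where $q$ has order $\nu\geq-1$, and put $w=\int_{x_0}\sqrt q$, which is defined up to sign. Take a flat disc of radius $r$ centred at $x_0$ and containing no other zero or pole. The $\nu+2$ rays $\{\re w=0\}$ cut it into {\bf sectors}, each of which is a flat half-disc. The map $h$ sends each sector onto a geodesic segment of length $r$ issuing from $h(x_0)$, parametrized by $|\re w|$. We call the germ of this segment the {\bf direction} of the sector. Applying \eqref{e:wkb} to a short segment which crosses one of the rays, we get:
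\begin{equation}\label{e:adjacent}
\text{the sectors on the two sides of a ray have different directions.}
\end{equation}

\begin{proof}
Assume that $q\neq0$, and let $\Sigma$ be the set of zeros of $\beta_\infty P_\infty$. On compact sets disjoint from $\Sigma$, we pass from a solution $(y,y_2)$ of the system to the vector $(y,y'/R_n)$. Since $y'=-\alpha_ny-\beta_ny_2$, this change of frame and its inverse have norm $e^{o(R_n)}$. In a coordinate $w$ with $q=\diff w^2$, equation \eqref{e:scalar} becomes a first order system with matrix
$$R_n\left[\begin{pmatrix}0&1\\1&0\end{pmatrix}+o(1)\right].$$
Its transport along a straight segment has norm $\exp\big(R_n(|\re\int\diff w|+o(1))\big)$. Indeed, the upper bound is Gronwall's inequality. For the lower bound, when $\re\int\diff w\neq0$, diagonalize the constant matrix and observe that the cone where the expanding coordinate is the larger one is invariant. This proves \eqref{e:wkb} away from $\Sigma$.

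The functions $R_n^{-1}\log\|M_n(x,y)\|$ are thus locally bounded away from $\Sigma$. By the maximum principle they are locally bounded everywhere. In particular $\pi$ acts on $T$.

Fix $p\in T$. Away from $\Sigma$, the function $v=d(h(\cdot),p)$ is locally of the form $c+|\re w-a|$. It is therefore subharmonic, with $|\nabla v|^2=|q|$ almost everywhere. A bounded subharmonic function on a punctured disc has square integrable gradient near the puncture. Hence $q$ has at most simple poles, and small circles around the points of $\Sigma$ have small flat length. The maximum principle now gives equicontinuity at these points, and \eqref{e:wkb} extends by continuity. At a simple pole there would be a single sector, contradicting \eqref{e:adjacent}. So $q$ is holomorphic.

If $q=0$, the limit matrix is nilpotent. The transport then has norm $e^{o(R_n)}$ away from the zeros of $\beta_\infty$, and hence everywhere.
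\end{proof}

We say that $h$ {\bf folds} at a zero $x_0$ of $q$ if the sectors at $x_0$ have only two distinct directions. By \eqref{e:adjacent} these directions alternate. Hence, near $x_0$, the map $h$ is invariant under the rotation of flat angle $2\pi$ about $x_0$. This rotation is not the identity, since the total angle at $x_0$ exceeds $2\pi$.

\section{Isomonodromic deformations force a fold}\label{s:fold}

Let $Z$ be an irreducible analytic component of the part of $\cN$ lying over $U$. It is invariant under conjugation. Let $K_Z$ be the normal subgroup of those $k\in\pi$ such that $\rho(k)=\pm1$ for all systems of $Z$.

Let $\cQ_Z$ be the set of pairs $(X,q)$, with $X\in U$ and $q$ a non-zero holomorphic quadratic differential, which arise as follows. There are systems of $Z$ with $X_n\to X$, and complex numbers $s_n\to\infty$, such that
$$[\beta_n:P_n/s_n^2]\longrightarrow[\beta_\infty:P_\infty],\qquad\beta_\infty\neq0,\qquad q=P_\infty/\beta_\infty .$$
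We call $(X,q)\in\cQ_Z$ {\bf generic} if, over some neighbourhood of $X$, no element of $\cQ_Z$ has more distinct zeros than $q$. All elements of $\cQ_Z$ close to a generic one then belong to the same stratum of quadratic differentials.

An {\bf arc} is a holomorphic family of irreducible systems $(X_u,A_u)$, defined for large $|u|$, such that $X_u$ has a limit in $U$ and $A_u$ is meromorphic at $u=\infty$. We normalize its fundamental matrices $B_u$ at a base point, so that $\rho_u$ is holomorphic in $u$.

\begin{lemma}\label{l:arc}
For every $(X,q)\in\cQ_Z$ there are an integer $m\geq1$ and an arc in $Z$, made of smooth points of $\cN$, such that:
\begin{enumerate}
\item[a)] $X_u\to X$ and $u^{-2m}P_u/\beta_u\to q$;
\item[b)] if $\rho_u(k)=\pm1$ for all $u$, then $k\in K_Z$.
\end{enumerate}
\end{lemma}

\begin{proof}
After a small perturbation, the systems in the definition of $\cQ_Z$ belong to the smooth locus $\cN^{\rm reg}$. Choose a smooth projective compactification of $\cN^{\rm reg}\times\C^*$ on which $X$, $s$, $[\beta:P/s^2]$ and the coordinates of $A$ extend to morphisms with projective targets. Our sequence accumulates at a point of this compactification. Take a small coordinate ball centred there. Its intersection with $\cN^{\rm reg}\times\C^*$ is connected, so it is an open subset of $Z\times\C^*$.

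Choose a point of this open set at which $\rho(k)\neq\pm1$ for all $k\notin K_Z$. This only excludes countably many proper analytic subsets. The line joining the centre of the ball to this point gives the arc, with the parameter $u$ defined by $s=u^m$.
\end{proof}

For $r_n\to\infty$ and $\lambda\in\C^*$, the systems of this arc with parameters $u_n=r_n\lambda$ form a tame sequence at scale $R_n=r_n^m$. Its differential is $\lambda^{2m}q$, and $\rho_n=\rho_{u_n}$ satisfies $\log\|\rho_n\|=O(R_n)$. The purpose of this section is to prove

\begin{proposition}\label{p:fold}
If $(X,q)$ is generic, then the limit map $h$ of this sequence folds at some zero.
\end{proposition}

In the rest of the section we write $q$ for $\lambda^{2m}q$. The symbol $\oint$ denotes the mean over the unit circle.

\subsection{Analytic discs of systems}

Cover $X$ by the interiors of finitely many closed coordinate discs, and lift them to $\wX$. Consider a holomorphic family of systems parametrized by $\zeta$ in the unit disc, with curves $t_n(\zeta)\in U$ and fundamental matrices $B_n(\zeta,\cdot)$. We put $h_n(\zeta,z)=B_n(\zeta,z)^{-1}o$ and
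$$v_n(\zeta)=\max\Big(|t_n(\zeta)-t_n(0)|,\ \sup_z\frac{d(h_n(\zeta,z),h_n(0,z))}{R_n}\Big),$$
where $z$ ranges over the chosen discs. This function is continuous and subharmonic.

\begin{lemma}\label{l:discs}
For every small $\eta>0$ there are such families in $Z$, holomorphic near the closed unit disc and with constant monodromy $\rho_n$, such that:
\begin{enumerate}
\item[a)] $t_n(0)$ tends to $X$, and $h_n(0,\cdot)$ tends to $h$;
\item[b)] $\oint\log^+\|A_n(\zeta)\|=O(\log R_n)$;
\item[c)] $v_n\leq\eta$ everywhere, and $\oint v_n\geq\eta/3$.
\end{enumerate}
\end{lemma}

\begin{proof}
\emph{The family of deformations.} Let $t(u)$ be the coordinate of $X_u$, and consider the locally closed analytic set
$$\cL=\{(t,u):\ t\in L_{\rho_u}\cap U\}.$$
It contains the graph of $t(u)$, and its slices $\{u=\text{const}\}$ have positive dimension along this graph. Hence some irreducible component $\cL_0$ containing the graph has dimension at least two. By Corollary \ref{c:Lclosed}, the slices of $\cL_0$ are closed analytic subsets of $U$. They have no isolated points, so all the systems parametrized by $\cL_0$ are non-rigid. These systems lie in $Z$, because $\cL_0$ is irreducible and the arc lies in no other component of $\cN$ over $U$.

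Let $V\subset\cM_0$ be the Zariski closure of the projection of $\cL_0$, and let $\Phi$ be the function given by Proposition \ref{p:bound}.

\smallskip
\emph{The centres.} The function $\Phi$ may vanish along the arc, so we first move off the arc slightly. Let $z_i=f_{ij}(t,z_j)$ be the changes of charts on the universal curve. The functions $B_u(z_i)$ define local frames of $E_{\rho_u}$ on each nearby curve $t$. The transition matrices between these frames are the transports of $A_u$ from $f_{ij}(t(u),z_j)$ to $f_{ij}(t,z_j)$. Put $t=t(u)+u^{-l}\tau$, with $l$ larger than the order of the pole of $A_u$. Then the transition matrices extend holomorphically to $u=\infty$, where they equal the identity.

We obtain a holomorphic family of bundles near the origin of the space with coordinates $(\tau,1/u)$, which is trivial at the origin. Its triviality locus is closed analytic near the origin, and for $u\neq\infty$ it is an open piece of $\cL$. One of its irreducible components contains $\{\tau=0\}$ and, for $u\neq\infty$, is a piece of $\cL_0$ of full dimension. In this component, choose a germ of curve through the origin on which neither $\Phi$ nor $1/u$ vanishes identically. Trivialize the bundles holomorphically along its normalization.

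This gives a meromorphic family of systems $(X',A')$. Evaluating it above $u_n$, we get systems $(X_n',A_n')$ in $\cL_0$, with monodromy $\rho_n$, such that
$$X_n'\to X,\qquad|\Phi(X_n')|\geq R_n^{-C},\qquad B_n'(z)B_{u_n}(z)^{-1}=O(1).$$
By Burnside's theorem, the coefficient matrices of $A'$ generate the full matrix algebra. The elementary matrices are thus polynomials in them, with coefficients meromorphic along the germ. Consequently, for $g_n\in G$,
\begin{equation}\label{e:gauge}
\|g_nA_n'g_n^{-1}\|\leq R_n^{O(1)}\quad\Longrightarrow\quad\|g_n\|\leq R_n^{O(1)}.
\end{equation}

\smallskip
\emph{The discs.} The slice of $\cL_0$ over $u_n$ contains a closed curve of $U$ through $X_n'$. Normalize it, take the component through this point of the part at distance less than $2\eta$ from $X'_n$, and uniformize that component by the unit disc. Almost all radial limits are at distance $2\eta$. After shrinking the disc slightly, we get a map $t_n$, holomorphic near the closed disc, such that $t_n(0)=X_n'$ and $|t_n-t_n(0)|\geq\eta$ on at least half of the circle. Choose a holomorphic family of systems $A_n(\zeta)$ over it, with monodromy $\rho_n$.

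Jensen's inequality gives $\oint\log|\Phi\circ t_n|\geq-C\log R_n$. Since $\Phi$ is bounded on $V\cap U$, Lemma \ref{l:logder} and Proposition \ref{p:bound} yield
$$\oint\log^+|A_n(\zeta)|=O(\log R_n).$$
Choose a smooth loop in $G$ which conjugates $A_n(\zeta)$, for $|\zeta|=1$, to a matrix of norm at most $2|A_n(\zeta)|$. Every smooth loop in $G$ is the product of a loop in $\mathrm{SU}(2)$ and a loop extending holomorphically to the disc \cite[Theorem 8.1.1]{PS}. Conjugating the family by the holomorphic factor, we obtain b). By subharmonicity, $\|A_n(0)\|\leq R_n^{O(1)}$. Then \eqref{e:gauge} shows that $h_n(0,z)$ is at distance $O(\log R_n)$ from $B_{u_n}(z)^{-1}o$, which gives a).

Finally, the component of $\{v_n<\eta\}$ containing $0$ is simply connected, by the maximum principle. On its boundary, $v_n=\eta$ on a set of harmonic measure at least $1/2$. Replace the unit disc by this component, uniformized and slightly shrunk. This gives c). It preserves a), and it does not increase the mean in b).
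\end{proof}

\subsection{Proof of Proposition \ref{p:fold}}

Assume that $h$ folds at no zero. Fix a small $\eta$ and take the families of Lemma \ref{l:discs}. Call a point $\zeta$ of the unit circle \emph{good} if $\|A_n(\zeta)\|\leq e^{\sqrt{R_n}}$. By b), the measure of the good points tends to $1$.

Consider any sequence of good points. We have $\|A_n(\zeta_n)\|\geq1$, for otherwise the limit of $h_n(\zeta_n,\cdot)$ would be a constant map at distance at most $\eta$ from $h$ on the charts. After conjugation in $\mathrm{SU}(2)$, which does not change $h_n$, the norm of $\beta_n$ is comparable to that of $A_n$. By Lemma \ref{l:logder} the sequence is tame. It therefore has a limit $(\hat X,\hat q,\hat h)$, where $\hat h$ takes its values in the same tree $T$.

The pair $(\hat X,\hat h)$ is $\eta$-close to $(X,h)$, and $\hat q$ is bounded independently of $\eta$. Since \eqref{e:wkb} determines the differential from the map, $\hat q$ is as close to $q$ as we wish when $\eta$ is small. As $(\hat X,\hat q)\in\cQ_Z$, it lies in the stratum of $(X,q)$.

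\smallskip
\emph{Step 1: the image of each zero can move in at most one direction.}
Let $x\in\wX$ be a zero of $q$, let $\hat x$ be the nearby zero of $\hat q$, and put $p=h(x)$ and $\hat p=\hat h(\hat x)$. Choose a point in each sector at $x$. Let $p_i$ be their images under $h$, in cyclic order, and $\hat p_i$ their images under $\hat h$. By \eqref{e:adjacent}, the point $\hat p$ lies on every segment $[\hat p_i,\hat p_{i+1}]$. Away from its ends, this segment coincides with $[p_i,p_{i+1}]$. Hence $\hat p\in[p_i,p_{i+1}]$ for all $i$.

If $\hat p\neq p$, it follows that the direction from $p$ to $\hat p$ is the direction of every second sector. Since $h$ does not fold at $x$, at most one direction has this property. We can therefore choose one of the points $p_i$, denoted by $p'$ and independent of the limit considered, such that $\hat p\in[p,p']$.

Fix a small closed disc $D_x$ in the corresponding sector, with $h(D_x)$ in the interior of $[p,p']$. Then $\hat h(D_x)\subset[p,p']$ as well. For the appropriate square root,
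\begin{equation}\label{e:height}
d(p,\hat h(z))=\delta_x+\re\int_{\hat x}^z\sqrt{\hat q}\quad\text{on }D_x,\qquad\text{where }\delta_x=d(p,\hat p)\geq0 .
\end{equation}
We make these choices for one lift $x$ of each zero of $q$, and let $z_x$ be the centre of $D_x$.

\smallskip
\emph{Step 2: a mean value property.}
Represent $p$ and $p'$ by sequences $p_n,p_n'\in\mathbb H$, and put
$$f_{x,n}(\zeta,z)=R_n^{-1}\,d(p_n,h_n(\zeta,z)),\qquad z\in D_x .$$
This function and its analogue for $p_n'$ are plurisubharmonic, and uniformly bounded by c). Their sum is $d(p,p')+o(1)$ at $\zeta=0$ and uniformly at the good points. We apply the submean inequality to both. For $z$ interior to $D_x$ and $\varepsilon$ small, we get
\begin{equation}\label{e:mean}
\oint f_{x,n}\big(\zeta,z+\varepsilon\varphi(\zeta)\big)=f_{x,n}\big(0,z+\varepsilon\varphi(0)\big)+o(1),
\end{equation}
uniformly over the functions $\varphi$ of the disc algebra with $|\varphi|\leq1$.

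Fix such a point $z$ and a small $r>0$, and set
$$F_n(\zeta)=\frac1{\pi r}\int_0^{2\pi}f_{x,n}(\zeta,z+re^{i\theta})\,e^{-i\theta}\,\diff\theta .$$
These functions are uniformly bounded. By \eqref{e:height}, they tend to $\sqrt{\hat q}(z)$ along good points, and
$$f_{x,n}(\zeta,z+a)=f_{x,n}(\zeta,z)+\re\big(aF_n(\zeta)\big)+O(|a|^2)+o(1)$$
at the good points and at $0$. Insert this in \eqref{e:mean}, for $\varphi$ and for $i\varphi$, and let $\varepsilon$ tend to zero. We obtain
$$\oint F_n\varphi=F_n(0)\varphi(0)+o(1),\qquad\text{uniformly for }|\varphi|\leq1 .$$
By duality, the $L^1$ distance on the circle from $F_n$ to the Hardy space $H^1$ tends to zero. The Riesz projection is of weak type $(1,1)$ and is bounded on $L^s$ for $1<s<\infty$; see \cite[Chapters III and IV]{Garnett}. Hence the negative frequency part of $F_n$ tends to zero in measure and is bounded in each of these spaces. It therefore tends to zero in each of them.

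Apply this to $3g-3$ general points $z^1,\dots,z^{3g-3}$ of one of the discs $D_x$, obtaining functions $F_n^j$. For every polynomial $Q$ we get
\begin{equation}\label{e:poly}
\oint Q(t_n,F_n^1,\dots,F_n^{3g-3})=Q(t_n,F_n^1,\dots,F_n^{3g-3})\big|_{\zeta=0}+o(1).
\end{equation}
Note that $t$ and the values $\sqrt{\hat q}(z^j)$ are local coordinates near $(X,q)$ on the bundle of quadratic differentials.

Let $\mu$ be the limit of the laws of the bounded vectors
$$\big(t_n(\zeta),\ (F_n^j(\zeta))_j,\ (f_{x,n}(\zeta,z_x))_x,\ v_n(\zeta)\big),\qquad|\zeta|=1 .$$
Each point of its support is a limit along good points, and so comes from a triple $(\hat X,\hat q,\hat h)$. The stratum is a complex submanifold near $(X,q)$. Hence a holomorphic function $\Psi$ on it is a uniform limit of polynomials near that point. By \eqref{e:poly}, if $\eta$ is small enough,
\begin{equation}\label{e:represent}
\int\Psi(\hat X,\hat q)\,\diff\mu=\Psi(X,q).
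\end{equation}
We shall use this for finitely many functions $\Psi$, which do not depend on $\eta$.

\smallskip
\emph{Step 3: the contradiction.}
Take $\varphi=0$ in \eqref{e:mean}, and $\Psi=\int_{\hat x}^{z_x}\sqrt{\hat q}$ in \eqref{e:represent}. Comparing with \eqref{e:height}, we find $\int\delta_x\,\diff\mu=0$. Since $\delta_x\geq0$, we have $\hat h(\hat x)=h(x)$ almost surely. By equivariance this holds at all zeros in $\wX$.

Triangulate $(X,q)$ by saddle connections. The triangulation persists nearby in the stratum, and the periods $\Pi_e$ of its edges determine $(\hat X,\hat q)$. By \eqref{e:wkb}, $|\re\Pi_e|$ is the distance between the images of the ends of $e$. Thus $\Pi_e(\hat X,\hat q)-\Pi_e(X,q)$ is almost surely purely imaginary. Its square has mean zero by \eqref{e:represent}, so it vanishes almost surely.

Hence, almost surely, $(\hat X,\hat q)=(X,q)$, and $\hat h=h$ on $D_x$ by \eqref{e:height}. The continuous function $d(h,\hat h)$ is defined on $X$. Away from the zeros it is locally a convex function of $\re w$. It is therefore subharmonic, hence constant, hence zero. So the last coordinate of our vector vanishes $\mu$-almost everywhere. This contradicts $\oint v_n\geq\eta/3$. \qed

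\section{From a fold to a correspondence}\label{s:corr}

\begin{proposition}\label{p:corr}
If $(X,q)\in\cQ_Z$ is generic, then $X$ has a $K_Z$-correspondence of degree at most $12g-12$.
\end{proposition}

We keep the arc of Lemma \ref{l:arc}, and now let $\lambda$ vary. Extend each point of $\wX$ to a local holomorphic section of the family of universal covers. The functions
$$\lambda\longmapsto r^{-m}\log\|M_{r\lambda}(x,y)\|$$
are non-negative and subharmonic. By Proposition \ref{p:wkb}, as $r\to\infty$ they are locally bounded on $\C^*$ and asymptotically equicontinuous in $(x,y)$. A diagonal extraction gives a sequence $r_n\to\infty$ along which they converge, for all $x,y\in\wX$, in $L^1_{\rm loc}$ and outside a fixed null set. Let $\lambda\mapsto d_\lambda(x,y)$ be the subharmonic limit.

For almost every $\lambda$, the function $d_\lambda$ is the distance induced by the limit map of the sequence $u_n=r_n\lambda$. It is thus a $\pi$-invariant pseudo-distance which satisfies the four point condition of trees, and formula \eqref{e:wkb} for the differential $\lambda^{2m}q$. An inequality between subharmonic functions which holds almost everywhere holds everywhere. So these properties hold for \emph{every} $\lambda\in\C^*$.

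\subsection{Propagation of folds}

For $x_0\in\wX$, write $w_{x_0}=\int_{x_0}\sqrt q$. A {\bf branch} at $(x_0,y_0)\in\wX\times\wX$ is an irreducible component of the germ of curve
$$w_{x_0}(x)^2=w_{y_0}(y)^2 .$$
The set $\cB$ of all branches is a Riemann surface, with uncountably many components. Its two projections to $\wX$ pull $q$ back to the same differential. The resulting flat metric is complete, since a path of finite length whose image tends to $(x_0,y_0)$ eventually satisfies the equation above. In particular, polygonal paths in $\wX$ lift through either projection.

We say that a branch is {\bf folded} if there is $\varepsilon>0$ such that $d_\lambda$ vanishes on a fixed representative of the branch for all $0<|\lambda|<\varepsilon$.

Let $b$ be a branch at $(x_0,y_0)$. Choose $r$ such that the open flat discs of radius $r$ about $x_0$ and $y_0$ contain no zero, except perhaps their centres. Let $b_r$ be the representative of $b$ in the product of these discs, and write $w=w_{x_0}(x)$ on it. For given $\lambda$, the components of $\{\re\lambda^mw\neq0\}$ in $b_r$ are called the sectors of $b$. Each of them projects isomorphically onto a sector at $x_0$ and a sector at $y_0$. The pairs $(\lambda,\sigma)$, where $0<|\lambda|<\varepsilon$ and $\sigma$ is a sector, form a finite covering $\Lambda_\varepsilon$ of the punctured disc.

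\begin{lemma}\label{l:propagation}
Assume that $d_\lambda(x_0,y_0)=0$ for $0<|\lambda|<\varepsilon$. Assume also that each component of $\Lambda_\varepsilon$ contains a pair $(\lambda,\sigma)$ such that $d_\lambda$ vanishes at some point of $\sigma$. Then $d_\lambda$ vanishes on all of $b_r$ for every sufficiently small $\lambda$.
\end{lemma}

\begin{proof}
The two projections of $\sigma$ define two geodesic segments for $d_\lambda$, of length $r|\lambda|^m$ and with the same origin. Let $e(\lambda,\sigma)\in[0,r|\lambda|^m]$ be the length of their common part. For $\xi\in\sigma$ we have
\begin{equation}\label{e:gromov}
\min\big(e(\lambda,\sigma),\,|\re\lambda^mw(\xi)|\big)=|\re\lambda^mw(\xi)|-\tfrac12\,d_\lambda(\xi).
\end{equation}
For fixed $\xi$, the right hand side is superharmonic in $\lambda$ as long as $\re\lambda^mw(\xi)\neq0$. Taking the supremum over $\xi$, we see that $e$ is lower semicontinuous on $\Lambda_\varepsilon$. Its zero set is thus closed. That set is also open, by the minimum principle applied to \eqref{e:gromov}. The hypothesis therefore gives $e>0$ everywhere.

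Let $c>0$ be the minimum of $e$ over $|\lambda|=\varepsilon/2$. For $\delta>0$, consider the harmonic function
$$H(\lambda)=r\delta^m\Big(1+m\log\frac{|\lambda|}{\delta}\Big).$$
It satisfies $H(\lambda)\leq r|\lambda|^m$, with equality for $|\lambda|=\delta$. If $\delta$ is small, then $H\leq c$ for $|\lambda|=\varepsilon/2$. Moreover $e-H\to+\infty$ as $\lambda\to0$.

Suppose that $e-H$ has a negative minimum over $0<|\lambda|\leq\varepsilon/2$. At a point where it is attained, we have $e<r|\lambda|^m$, so we can choose $\xi\in\sigma$ with $|\re\lambda^mw(\xi)|>e$. The function \eqref{e:gromov} minus $H$ is superharmonic and has a local minimum at this point. It is therefore locally constant, and so is $e-H$. The set where the minimum is attained is then open and closed, which is absurd.

Hence $e\geq H$. This gives $e=r\delta^m$ over $|\lambda|=\delta$, for all small $\delta$. The conclusion follows from \eqref{e:gromov} and continuity.
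\end{proof}

\begin{lemma}\label{l:components}
The folded branches form a union of connected components of $\cB$.
\end{lemma}

\begin{proof}
They clearly form an open set. Let $b$ be a limit of folded branches, centred at $(x_0,y_0)$. Take a folded branch $b'\neq b$ at a small distance $r'$ from $b$. Lemma \ref{l:propagation} applies to $b'$ with the radius $r'$. For small $\lambda$, the function $d_\lambda$ therefore vanishes on an open subset of $b_r$ which has $(x_0,y_0)$ in its closure. In particular $d_\lambda(x_0,y_0)=0$. When $\lambda$ turns repeatedly around the origin, each sector of $b$ turns all the way around $b_r$, and so comes to meet this open subset. Lemma \ref{l:propagation} now shows that $b$ is folded.
\end{proof}

The graph of each $k\in\pi$ is a component of $\cB$. Let $K$ be the set of those $k$ whose graph is folded. It is a normal subgroup of $\pi$.

\begin{lemma}\label{l:kernel}
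We have $K\subset K_Z$.
\end{lemma}

\begin{proof}
Let $k_1,k_2\in K$, and consider the holomorphic function
$$F(u)=\tr\,[\rho_u(k_1),\rho_u(k_2)]-2 .$$
There are a flat disc $D\subset\wX$ and $\varepsilon>0$ such that $d_\lambda(x,k_ix)=0$ for $x\in D$ and $|\lambda|<\varepsilon$. For almost every such $\lambda$, choose $x,y\in D$ with $\ell=d_\lambda(x,y)\geq c|\lambda|^m$, and put $u=r_n\lambda$ and $R_n=r_n^m$.

The matrices $M_u(x,k_ix)=B_u(x)\rho_u(k_i)B_u(x)^{-1}$ have norm $e^{o(R_n)}$. So do their conjugates $M_u(y,k_iy)$ by the matrix $M_u(x,y)$, whose norm is $e^{(\ell+o(1))R_n}$. By the singular value decomposition of $M_u(x,y)$, there is a unitary basis in which both matrices $M_u(x,k_ix)$ have their lower left entry bounded by $e^{(-2\ell+o(1))R_n}$. The commutator of two upper triangular matrices has trace $2$, so
$$\limsup_n\ r_n^{-m}\log|F(r_n\lambda)|\leq-2c|\lambda|^m .$$
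These functions of $\lambda$ are locally bounded above. By Fatou's lemma, for some $\delta>0$ the mean of $\log|F|$ on the circle $|u|=\delta r_n$ is at most $-c'r_n^m$ for large $n$, with $c'>0$. If $F$ were not identically zero, this mean would be a convex function of $\log|u|$, hence at least $-C\log|u|$. So $F\equiv0$.

Thus $\rho_u(K)$ is not Zariski dense. Its Zariski closure is normal in $G$ by Lemma \ref{l:dense}, so $\rho_u(K)\subset\{\pm1\}$. We conclude by Lemma \ref{l:arc} b).
\end{proof}

\subsection{Proof of Proposition \ref{p:corr}}

Call a point $x\in\wX$ \emph{apparent} if the graph of the rotation of flat angle $2\pi$ about $x$ is a folded branch at $(x,x)$. All regular points are apparent, and by \eqref{e:adjacent} an apparent zero has even order. If there is a folded branch at $(x,y)$, then $x$ is apparent if and only if $y$ is. To see this, move along the branch through the angle $2\pi$ and use the triangle inequality.

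Apply Proposition \ref{p:fold} to a value $\lambda_0$ outside the exceptional null set. It gives a zero $x_0$ such that $d_{\lambda_0}$ vanishes, near $(x_0,x_0)$, on the graph of the rotation of angle $2\pi$. Every component of $\Lambda_\varepsilon$, for $\varepsilon>|\lambda_0|$, has a point above $\lambda_0$. So this non-diagonal branch is folded, by Lemma \ref{l:propagation}. Let $\cC$ be the component of $\cB$ which contains it. By Lemma \ref{l:components}, all of $\cC$ is folded.

We distinguish two cases. The dichotomy is analogous to the one in Simpson's study of the leaves of holomorphic one-forms \cite{SimpsonLeaves}.

\smallskip
\emph{Case 1: some point $x_1$ is not apparent.} Let $\cC'$ be the quotient of $\cC$ by its stabilizer in $\pi\times\pi$. It is a complete flat surface made of branches in $X\times X$. Its points above the image of $x_1$ are branches whose second centre is not apparent, and hence is a zero $y$ of $q$. There are finitely many of them, and the sum of their local degrees over the first factor is at most
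$$\sum_{y}(\operatorname{ord}_yq+2)\leq12g-12 .$$
By lifting paths, we see that every point of $\cC'$ lies within distance $\operatorname{diam}(X,|q|)$ of this finite set. So $\cC'$ is compact, of degree at most $12g-12$ over the first factor. The two projections have the same degree, as one sees by comparing areas.

Let $(k_1,k_2)$ stabilize $\cC$, and let $(x,y)$ vary in a small piece of $\cC$. For small $\lambda$ we have $d_\lambda(x,y)=d_\lambda(k_1x,k_2y)=0$, and hence $d_\lambda(y,k_1^{-1}k_2y)=0$. Thus $k_1^{-1}k_2\in K\subset K_Z$, and $\cC'$ maps to $W_{K_Z}(X)$. Its image contains a non-diagonal branch through a point of $\Delta$. It is the required correspondence.

\smallskip
\emph{Case 2: every point is apparent.} We show that this cannot happen. All zeros have even order, so $q=\diff w^2$ for a holomorphic function $w$ on $\wX$. Write $x\approx y$ if $w(x)=w(y)$ and the branches of the curve $\{w(x')=w(y')\}$ at $(x,y)$ are folded. These branches differ from one another by rotations through multiples of $2\pi$, so all of them are folded as soon as one is. Hence $\approx$ is an equivalence relation. By Lemma \ref{l:components}, it is open and closed in $\{w(x)=w(y)\}$.

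Polygonal paths in $\C$ lift through $w$. By what precedes, the class of the endpoint of a lift depends only on the path and on the class of the initial point. Moreover there is $\varepsilon>0$ such that two points of $\wX$ at distance less than $\varepsilon$, with the same value of $w$, are equivalent. So loops of length less than $\varepsilon$ act trivially on classes, and so does a path followed by its inverse. Since $\C$ is simply connected, all polygonal loops act trivially. Therefore $w(x)=w(y)$ implies $x\approx y$.

The group $\pi$ acts on $w$ by maps $w\mapsto\pm w+c$, and we have just shown that the kernel of this action lies in $K$. By Lemma \ref{l:kernel}, the group $\rho_u(\pi)$ is solvable. This contradicts Lemma \ref{l:dense}. \qed

\section{Proof of the main theorem}\label{s:proof}

We first check that ramified pull-backs are not rigid. The curve $Y$ has genus at least two, by irreducibility. There are then only finitely many non-constant maps from $X$ to $Y$, so moving the branch values does change $X$. The theorem of de Franchis also shows that the pull-backs on $X$ form a Zariski closed subset of the space $\Syst^{\rm irr}(X)$ of classes of irreducible systems on $X$.

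Suppose that $X$ carries infinitely many classes of non-rigid systems which are not ramified pull-backs. By Proposition \ref{p:algebraic}, there is an irreducible algebraic curve of non-rigid classes in $\Syst^{\rm irr}(X)$ which contains only finitely many pull-backs. Since $\Syst^{\rm irr}(X)$ is open in an affine variety, some invariant polynomial is unbounded along a branch of this curve. After a ramified change of parameter, this branch lifts to an arc $(X,A_u)$ with $|A_u|\to\infty$.

Choose the ball $U$ around $X$, and a component $Z$ containing the arc. Proposition \ref{p:bound}, applied to $V=\{X\}$, shows that $\|P_u\|/\|\beta_u\|\to\infty$. Along a sequence $u_n\to\infty$, the systems are thus tame at scale $(\|P_{u_n}\|/\|\beta_{u_n}\|)^{1/2}$, with a non-zero differential. This differential is holomorphic by Proposition \ref{p:wkb}. So $\cQ_Z$ has an element above $X$.

For each open neighbourhood of $X$, choose above it an element $(X',q')$ of $\cQ_Z$ with as many distinct zeros as possible. This element is generic. By Proposition \ref{p:corr}, the curve $X'$ has a $K_Z$-correspondence of degree at most $12g-12$. By Lemma \ref{l:closed}, so does $X$. Lemma \ref{l:pullback} then shows that all the systems $(X,A_u)$ are ramified pull-backs, a contradiction.

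The fibre of $\cN\to\cM$ over $X$ is therefore the union of the pull-backs and of finitely many further conjugacy classes. Each of these classes is an irreducible component of the fibre. The number of irreducible components of the fibres of a morphism of varieties is bounded, and such a bound can be taken for $N(g)$. \qed

\begin{proof}[Proof of Corollary \ref{c:curves}]
Take the exceptional set of Theorem \ref{t:main}. The system of $f$ is not a ramified pull-back, since $f$ would otherwise factor locally through a ramified map.

It is also irreducible. Indeed, $\Gamma$ has no non-trivial unipotent element, so a reducible subgroup of $\Gamma$ lies in a maximal torus $H$. The fundamental matrix would then induce a holomorphic map from $X$ to the affine variety $G/H$, necessarily constant. Thus $f$ would factor through the curve $H/\rho(\pi)$. This is impossible for a generically injective map from a curve of genus at least two.

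If the system of $f$ is not exceptional, it is therefore rigid. A small deformation of $(X,f)$ has the same monodromy, because $\Gamma$ is discrete. So it has the same curve and a conjugate system, and it is a translate of $f$.
\end{proof}

\section{The exceptional systems}

Theorem \ref{t:main} leaves little room for further examples.

\begin{corollary}
\begin{enumerate}
\item[a)] In $\Syst^{\rm irr}$, which has dimension $6g-6$, every irreducible component of the non-rigid locus of dimension greater than $3g-3$ consists of ramified pull-backs.
\item[b)] If an irreducible system $(X,A)$ is not a ramified pull-back, then $(X,sA)$ is rigid for all but at most $2N(g)$ values of $s\in\C^*$.
\end{enumerate}
\end{corollary}

\begin{proof}
If a component contains a system which is not a ramified pull-back, then this system is isolated in its fibre over $\Teich$. This gives a). For b), some invariant quadratic form is non-zero at $A$, by irreducibility. Hence $sA$ and $s'A$ are conjugate only if $s'=\pm s$.
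\end{proof}

Our argument starts from a family of non-rigid systems whose monodromy goes to infinity while the curves have a smooth limit. A component of $\cN$ which, modulo conjugation, is finite over a closed subvariety of $\cM$ contains no such family. To prove that $N(g)=0$, one would in particular have to exclude components of this kind. This remains open.

\section{Appendix: algebraicity of the non-rigid locus}

We prove Proposition \ref{p:algebraic}. Let $\mathrm{Con}\to\cM$ be the moduli space of irreducible holomorphic $G$-connections on curves of genus $g$. It is a smooth quasi-projective variety. Isomonodromic deformations are the leaves of an algebraic foliation on it, transverse to the projection to $\cM$ \cite[\S8]{SimpsonModuli}. The connections whose bundle is trivial form a locally closed algebraic subset $\mathcal T$, and the variety of irreducible systems maps algebraically onto $\mathcal T$. A system is non-rigid exactly when the leaf through the corresponding point $\xi\in\mathcal T$ meets $\mathcal T$ in positive dimension at $\xi$.

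Let $(\mathcal O_\xi,\mathfrak m)$ be the local ring of this intersection. Locally on $\mathrm{Con}$, choose equations for $\mathcal T$, and lift \'etale coordinate vector fields of $\cM$ to algebraic vector fields tangent to the foliation. The Taylor coefficients of the equations along the leaf through $\xi$ are then regular functions of $\xi$. For each $j$, the dimension of $\mathcal O_\xi/\mathfrak m^j$ is the corank of a matrix made of these coefficients. The condition $\dim\mathcal O_\xi/\mathfrak m^j\geq j$ is therefore Zariski closed on $\mathcal T$. The ring $\mathcal O_\xi$ has positive dimension if and only if this condition holds for all $j$. \qed

\end{document}
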